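# Asymptotic uniform smoothness and convexity are not coarse Lipschitz invariants of reflexive spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer Problems 2 and 3 of Godefroy, Lancien and Zizler in the negative. A reflexive space with no asymptotically uniformly smooth renorming can coarse Lipschitz embed into a reflexive asymptotically uniformly smooth space. A reflexive space with no asymptotically uniformly convex renorming can even be uniformly homeomorphic to a reflexive asymptotically uniformly convex space. Consequently, no family of graphs characterizes either renorming property among reflexive spaces. On the positive side, we give a purely metric characterization of asymptotic uniform convexifiability for all separable reflexive spaces. We also prove that, among such spaces with nontrivial type, this property is a coarse Lipschitz invariant, detected by one explicit sequence of bundle graphs.

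## 1. Introduction

All Banach spaces are real. A map $F:X\to Y$ is a *coarse Lipschitz embedding* if there are $A\ge1$ and $B\ge0$ with
$$A^{-1}\|x-y\|-B\le\|Fx-Fy\|\le A\|x-y\|+B\qquad(x,y\in X).\tag{1}$$
Every uniform homeomorphism between Banach spaces is such a map. We write AUS and AUC for asymptotically uniformly smooth and asymptotically uniformly convex. A space is *AUS-able* or *AUC-able* if it has an equivalent norm with the corresponding property.

Two basic questions of the nonlinear asymptotic theory are Problems 2 and 3 in the survey [GLZ].

* If $X$ coarse Lipschitz embeds into a reflexive AUS space, is $X$ AUS-able?
* If $X$ coarse Lipschitz embeds into an AUC space, is $X$ AUC-able?

The first is restated in [BLMS2, Problem 5.8]. To my knowledge both have remained open. A characterization of either property by forbidden graphs, in the style of Bourgain's characterization of superreflexivity, would force a positive answer among the spaces it covers.

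### Previous results

* Godefroy, Kalton and Lancien [GKL] proved that AUS-ability is preserved by uniform homeomorphisms.
* Baudier, Kalton and Lancien [BKL] proved that the class of reflexive spaces that are *both* AUS-able and AUC-able is stable under coarse Lipschitz embeddings. They also showed that $X$ must be reflexive in the first question.
* Kalton and Randrianarivony [KR] and Kalton [K2] showed that spreading models in $X$ inherit estimates from the asymptotic moduli of the target. Reflexive asymptotic-$c_0$ spaces form a stable class [BLMS1].
* Baudier et al. [B+] proved that the countably branching diamonds characterize AUC-ability among reflexive spaces with an unconditional asymptotic structure. Swift [S] extended this to the family generated by any nontrivial countably branching bundle graph.
* Following Baudier's nonreflexive separation of midpoint convexity from AUC-ability [Ba], OpenAI [O1] showed that the diamonds do not characterize AUC-ability among all reflexive spaces. This left open whether other graphs do.

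### New results

Here $\operatorname{Sz}$ denotes the Szlenk index. Fix any $1<p<\infty$.

**Theorem A.** *There is a separable reflexive space that is not AUS-able and that coarse Lipschitz embeds into the reflexive $p$-AUS space*
$$Y_p=\Big(\sum_{k\in\mathbb N,\ k\ge p}\ell_k\Big)_{\ell_p}.$$
*Moreover, for every countable ordinal $\alpha$, some separable reflexive space $X$ with $\operatorname{Sz}(X)>\alpha$ coarse Lipschitz embeds into a reflexive $p$-AUS space with an unconditional basis.*

**Theorem B.** *For every countable ordinal $\alpha\ge\omega$ there are uniformly homeomorphic separable reflexive spaces $X$ and $Y$ such that $Y$ is $p$-AUC and has an unconditional finite-dimensional decomposition, while $\operatorname{Sz}(X^*)>\alpha$. In particular, $X$ is not AUC-able.*

**Corollary.** *There is no family of connected graphs, or of uniformly discrete metric spaces, whose equi-bi-Lipschitz embeddability into a separable reflexive space is equivalent to the failure of AUS-ability. The same holds for AUC-ability.*

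Indeed, a bi-Lipschitz embedding of a uniformly discrete space into $X$ can be dilated and then composed with a map satisfying (1). This multiplies the distortion by at most $4A^2$. So every such family that embeds into the spaces $X$ above also embeds into their targets.

In Section 5 we define weighted graphs called *iterated brooms*, and two numbers $b_n(X)\le\beta_n(X)$ that depend only on the metric of $X$. They measure how well a $1$-Lipschitz map on an iterated broom of depth $n$ can separate sibling vertices. The number $\beta_n$ allows all weights. The number $b_n$ uses one explicit bundle graph.

**Theorem C.** *A separable reflexive space $X$ is AUC-able if and only if $\beta_n(X)\to0$. If $X$ has nontrivial type, this is also equivalent to $b_n(X)\to0$.*

**Theorem D.** *Let $X$ be a separable Banach space with nontrivial type that coarse Lipschitz embeds into a reflexive AUC space $Y$. Then $X$ is reflexive and AUC-able. If $Y$ is $q$-AUC, then $X$ has an equivalent $q'$-AUC norm for every $q'>q$.*

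Type passes to coarse Lipschitz embedded spaces by Ribe's theorem (see [GLZ]). Hence the class of separable reflexive AUC-able spaces with nontrivial type is stable under coarse Lipschitz embeddings. No unconditionality is needed. Theorem B shows that the type assumption cannot be dropped.

### Sources of ideas

The cutoff coordinates in Section 3 are in the spirit of Aharoni's embedding into $c_0$ [A]. The gluing in Lemma 4.1 is Ribe's method [R]; see [BL, Chapter 10]. Recursive tree norms of the kind used in Section 4 appear in [O2], in the study of midpoint convexity. Here we let the exponents tend to $1$ over the nodes and straighten the norm by an almost additive change of variables. Section 5 uses the self-improvement argument of Johnson and Schechtman [JS] and Ostrovskii's idea [Os] of imposing lower bounds only on selected pairs of points.

## 2. Preliminaries

For an infinite-dimensional space $X$, with $E$ ranging over its closed subspaces of finite codimension, put
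$$\bar\delta_X(\tau)=\inf_{x\in S_X}\sup_E\inf_{u\in S_E}\|x+\tau u\|-1,\qquad
\bar\rho_X(\tau)=\sup_{x\in S_X}\inf_E\sup_{u\in S_E}\|x+\tau u\|-1 .$$
The space is AUC if $\bar\delta_X(\tau)>0$ for all $\tau>0$, and AUS if $\bar\rho_X(\tau)=o(\tau)$ as $\tau\to0$. It is $p$-AUC if $\bar\delta_X(\tau)\ge c\tau^p$ on $(0,1]$, and $p$-AUS if $\bar\rho_X(\tau)\le C\tau^p$. Finite-dimensional spaces have all these properties by convention and are ignored below.

The definition and the convexity of the norm give
$$\liminf_j\|e+u_j\|\ge1+\bar\delta_X(\tau)\quad\text{if }\|e\|=1,\ u_j\to0\text{ weakly, and }\|u_j\|\ge\tau.\tag{2}$$
If a space has a finite-dimensional decomposition for which disjointly supported vectors satisfy $\|x+y\|^p\le\|x\|^p+\|y\|^p$, then it is $p$-AUS. The reverse inequality implies that it is $p$-AUC.

Let $Z$ be separable and reflexive, and let $K\subset Z$ be weakly compact. Let $s_\varepsilon(K)$ be the set of points of $K$ all of whose relative weak neighborhoods have diameter greater than $\varepsilon$. Iterate this operation, taking intersections at limit ordinals. Then $\operatorname{Sz}(Z^*,\varepsilon)$ is the least $\alpha$ with $s_\varepsilon^\alpha(B_Z)=\emptyset$, and $\operatorname{Sz}(Z^*)=\sup_\varepsilon\operatorname{Sz}(Z^*,\varepsilon)$.

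**Renorming theorem** ([KOS], [GKL]). *For separable reflexive $Z$, the following are equivalent: $Z$ is AUC-able; $Z^*$ is AUS-able; $\operatorname{Sz}(Z^*,\varepsilon)$ is finite for every $\varepsilon>0$. If $\operatorname{Sz}(Z^*,\varepsilon)=O(\varepsilon^{-q})$, then $Z$ has an equivalent $q'$-AUC norm for every $q'>q$.*

Let $\mathbb N=\{1,2,\dots\}$. A *tree* is a nonempty set $T$ of finite sequences from $\mathbb N$ that is closed under initial segments and has no infinite branch. We also require that every node $t$ is either a leaf or has all $tj$, $j\in\mathbb N$, as children. We write $s\preceq t$ if $s$ is an initial segment of $t$, and $|t|$ for the length of $t$. Since there is no infinite branch, definitions and proofs may proceed by induction from children to parents. A norm of the empty family of children is $0$.

Put $T_0=\{\emptyset\}$. For a countable ordinal $\alpha>0$, let $T_\alpha$ consist of a root whose $j$-th child carries a copy of $T_{\alpha_j}$. Here $\alpha_j=\alpha-1$ if $\alpha$ is a successor, and $\alpha_j\uparrow\alpha$ if it is a limit. Thus $T_n=\mathbb N^{\le n}$.

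Derived sets are weakly closed, so induction on $\alpha$ gives the following.

**Lemma 2.1.** *Let $(y_t)_{t\in T_\alpha}\subset B_Z$. Suppose that at every non-leaf $t$ we have $y_{tj}\to y_t$ weakly and $\|y_{tj}-y_t\|>\varepsilon$ for all $j$. Then $y_\emptyset\in s_\varepsilon^\alpha(B_Z)$.*

## 3. Smoothness: proof of Theorem A

For a tree $T$ and $x\in c_{00}(T)$, put
$$S_tx=\sum_{s\preceq t}x(s),\qquad
\sigma_t(x)=\max_{u\succeq t}\Big|\sum_{t\preceq s\preceq u}x(s)\Big|,\qquad
\sigma(x)=\sigma_\emptyset(x)=\max_t|S_tx|.$$
The $\sigma_t$ are seminorms, and $\sigma_t\le2\sigma_s$ when $s\preceq t$.

The functionals $S_t$ obstruct AUS renormings. The next lemma shows that, nonlinearly, $S_tx$ only needs to be recorded at the few nodes where $\sigma_t(x)$ is large.

**Lemma 3.1.** *Let $T$ be a tree and $0<\varepsilon<R$. There are a finite set $I$ and a map $\phi:c_{00}(T)\to c_{00}(T\times I)$ such that:*

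1. *$\|\phi x-\phi y\|_\infty\le3\sigma(x-y)$;*
2. *$\sigma(x-y)\le50\|\phi x-\phi y\|_\infty+\varepsilon$ whenever $\sigma(x-y)\le R$;*
3. *$(\phi x)(t,i)=0$ unless $\sigma_t(x)>\varepsilon/16$. In particular $\phi(0)=0$.*

*Proof.* For each integer power of two $\delta\in[\varepsilon/16,R]$, define
$$\phi_{t,\delta}(x)=\min\{(\sigma_t(x)-\delta)^+,\delta\}\,\exp\!\Big(\frac{iS_tx}{8\delta}\Big).$$
The coordinates of $\phi x$ are the real and imaginary parts of these numbers. Property 3 is clear.

Put $z=x-y$ and $\rho=\sigma(z)$. The amplitudes of $\phi_{t,\delta}(x)$ and $\phi_{t,\delta}(y)$ are at most $\delta$ and differ by at most $2\rho$. Their phases differ by at most $\rho/(8\delta)$. This proves property 1.

For property 2 we may assume $\varepsilon\le\rho\le R$. Choose an admissible $\delta$ with $8\delta\le\rho\le16\delta$. Choose $u$ with $|S_uz|=\rho$, and let $t\preceq u$ be the first node with $|S_tz|\ge\rho/2$. The sum of $z$ over the strict predecessors of $t$ has absolute value less than $\rho/2$. Hence
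$$\sigma_t(z)\ge\rho/2\ge4\delta .$$
One of $\sigma_t(x),\sigma_t(y)$ is therefore at least $2\delta$, so one of the two amplitudes equals $\delta$. The phases differ by $\theta=|S_tz|/(8\delta)\in[1/2,2]$. Consequently
$$|\phi_{t,\delta}(x)-\phi_{t,\delta}(y)|\ge\delta\sin\theta\ge\frac{\rho\sin(1/2)}{16}.$$
Since $\sin(1/2)/(16\sqrt2)>1/50$, property 2 follows. ∎

**Lemma 3.2.** *Suppose that for every $m\in\mathbb N$ there is a $C$-Lipschitz map $F_m:2^mB_X\to Z_m$ with $F_m(0)=0$ and*
$$\|x-y\|\le C\|F_mx-F_my\|+1,$$
*where $C$ does not depend on $m$. Then $X$ coarse Lipschitz embeds into $\mathbb R\oplus_p(\sum_mZ_m)_{\ell_p}$.*

*Proof.* Let $\chi:[0,\infty)\to[0,1]$ be $16$-Lipschitz, equal to $1$ on $[1/8,1/2]$, and equal to $0$ outside $(1/16,1)$. The maps $x\mapsto\chi(2^{-m}\|x\|)F_mx$, extended by zero, are $17C$-Lipschitz on $X$. At most four of them are nonzero at any point. Thus
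$$Fx=\Big(\|x\|,\big(\chi(2^{-m}\|x\|)F_mx\big)_m\Big)$$
is Lipschitz.

For the lower bound, we may assume $\|y\|\le\|x\|$ and $\|x\|\ge1$. If $\|y\|\le\|x\|/2$, the first coordinates differ by at least $\|x-y\|/3$. Otherwise choose $m\ge1$ with $2^{m-2}<\|x\|\le2^{m-1}$. Both $m$-th cutoffs equal $1$, so $\|Fx-Fy\|\ge(\|x-y\|-1)/C$. ∎

### The embedding into $Y_p$

For $n\ge1$, let $X_n$ be the completion of $c_{00}(T_n)$ under
$$\|x\|^p=\|x\|_p^p+\sigma(x)^p,$$
and let $X=(\sum_nX_n)_{\ell_p}$. Since $\sigma(x)\le(n+1)\|x\|_p$, each $X_n$ is isomorphic to $\ell_p$. So $X$ is separable and reflexive.

The functionals $S_t$ belong to $B_{X_n^*}$. The differences $S_{tj}-S_t=e_{tj}^*$ tend weakly to zero as $j\to\infty$ and have norm at least $2^{-1/p}>1/2$. By Lemma 2.1, $\operatorname{Sz}(X,1/2)>n$ for all $n$. Hence $X$ is not AUS-able.

Fix $R=2^m$. For each $n$, let $\phi_n$ be given by Lemma 3.1 for $T_n$, with parameters $\varepsilon=2^{-n}$ and $2R$.

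Suppose $x\in c_{00}(T_n)$ and $\|x\|\le R$. If $\sigma_t(x)>\varepsilon/16$, then some $s\succeq t$ satisfies $|x(s)|>\varepsilon/(16(n+1))$. There are at most $(16(n+1)R/\varepsilon)^p$ such nodes $s$, and each has at most $n+1$ initial segments. Thus the support of $\phi_nx$ has size at most a number $N(m,n)$ independent of $x$.

Choose distinct even integers $k(m,n)\ge p$ with $(2N(m,n))^{1/k(m,n)}\le2$. For $x,y$ in the ball of radius $R$,
$$\|\phi_nx-\phi_ny\|_\infty\le\|\phi_nx-\phi_ny\|_{k(m,n)}\le2\|\phi_nx-\phi_ny\|_\infty .$$
For finitely supported $x=(x_n)\in RB_X$, set
$$F_mx=\big(x,(\phi_nx_n)_n\big)\in\ell_p\oplus_p\Big(\sum_n\ell_{k(m,n)}\Big)_{\ell_p},$$
where the first component carries the ordinary $\ell_p$-norm. Lemma 3.1 and Minkowski's inequality give
$$\|F_mx-F_my\|\le6\|x-y\|,\qquad\|x-y\|\le50\|F_mx-F_my\|+1.\tag{3}$$
Extend $F_m$ to $RB_X$ by continuity. Lemma 3.2 embeds $X$ into $\ell_p\oplus_p(\sum_{m,n}\ell_{k(m,n)})_{\ell_p}$. This space is isometric to a subspace of $Y_p$: take one unit vector from each odd summand to obtain the copy of $\ell_p$.

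### Arbitrarily large Szlenk index

Let $T=T_\alpha$, and let $X^\alpha$ be the completion of $c_{00}(T)$ under
$$\|x\|^p=\sum_{t\in T}2^{-|t|}\sigma_t(x)^p.$$
If $x_j$ is the restriction of $x$ to the subtree at the $j$-th child of the root, then
$$\|x\|^p=\sigma(x)^p+\tfrac12\sum_j\|x_j\|^p,\qquad
|x(\emptyset)|\le\sigma(x)\le|x(\emptyset)|+\sup_j\|x_j\| .$$
So $X^\alpha$ is isomorphic to $\mathbb R\oplus(\sum_jX^{\alpha_j})_{\ell_p}$, and it is reflexive by induction. We have $\|S_t\|\le1$ and $\|e_t\|^p<2$. As before, Lemma 2.1 gives $\operatorname{Sz}(X^\alpha)>\alpha$.

Fix $R=2^m$ and positive numbers $(\varepsilon_r)_{r\in T}$ with $\sum_r\varepsilon_r^p\le1$. For each $r\in T$, apply Lemma 3.1 to the subtree rooted at $r$, with parameters $\varepsilon_r$ and $2^{1+|r|/p}R$. Regard the resulting map as $\phi^r:c_{00}(T)\to c_{00}(T\times I_r)$.

Let $\|x\|\le R$. Every initial segment $s$ of a node in the support of $\phi^rx$ satisfies $\sigma_s(x)>\varepsilon_r/32$. The number of such $s$ of length $d$ is at most $N_d=2^d(32R/\varepsilon_r)^p$. Choose finite exponents $k_d\ge p$ with $\prod_{d\ge1}(2N_d)^{1/k_d}\le2$, and define recursively
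$$\nu_t(z)=\max\Big\{\max_{i\in I_r}|z(t,i)|,\ \big\|(\nu_{tj}(z))_j\big\|_{k_{|t|+1}}\Big\}.$$
Let $Z_{m,r}$ be the completion of $c_{00}(T\times I_r)$ under $\nu_\emptyset$. Induction from children to parents shows three things.

* The space $Z_{m,r}$ is reflexive and has a $1$-unconditional basis.
* Disjointly supported vectors satisfy $\nu_t(z+z')^p\le\nu_t(z)^p+\nu_t(z')^p$. This uses the triangle inequality in $\ell_{k_d/p}$.
* If $z=\phi^rx-\phi^ry$ with $\|x\|,\|y\|\le R$, then $\nu_t(z)\le\|z\|_\infty\prod_{d>|t|}(2N_d)^{1/k_d}$. Hence $\|z\|_\infty\le\nu_\emptyset(z)\le2\|z\|_\infty$.

Therefore $F_mx=(2^{-|r|/p}\phi^rx)_{r\in T}$ maps the finitely supported vectors of $RB_{X^\alpha}$ into $(\sum_rZ_{m,r})_{\ell_p}$ and satisfies (3). Extend it by continuity and apply Lemma 3.2. The resulting target is reflexive, has an unconditional basis, and is $p$-AUS. This proves Theorem A. ∎

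## 4. Convexity: proof of Theorem B

### A gluing lemma

A positively homogeneous bijection $f$ between Banach spaces is a *$(C,\varepsilon)$-equivalence* if both $g=f$ and $g=f^{-1}$ have the following properties.

* **(E1)** $\|gx-gy\|\le C\|x-y\|+\varepsilon(\|x\|+\|y\|)$ for all $x,y$.
* **(E2)** For every $\varepsilon'>0$, (E1) holds with $\varepsilon'$ in place of $\varepsilon$ and some finite $C'$ in place of $C$.

By Minkowski's inequality, a $(C,\varepsilon)$-equivalence $U\to V$ induces one from $\ell_p(U)$ to $\ell_p(V)$, coordinatewise.

**Lemma 4.1.** *Suppose that $W$ is isometric to $W\oplus_pW$, and that $f_k:Z_k\to W$ is a $(C,4^{-k})$-equivalence for each $k\ge1$. Then $Z=(\sum_kZ_k)_{\ell_p}$ is uniformly homeomorphic to $W\oplus_pZ$.*

*Proof.* Let $J:W\oplus_pW\to W$ be a linear isometry onto $W$. Define
$$O_\theta(a,b)=(a\cos\theta+b\sin\theta,\,-a\sin\theta+b\cos\theta),$$
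$$U_0(w,a,b)=(J(w,a),b),\qquad U_\theta=O_{-\theta}\,U_0\,(\mathrm{Id}\oplus O_\theta).$$
The operators $U_\theta:W^3\to W^2$ and their inverses are uniformly bounded and Lipschitz in $\theta$. A direct computation gives $U_{\pi/2}(w,a,b)=(a,J(w,b))$.

For $s\in[k,k+1]$, define $G_s:W\oplus_pZ\to Z$ as follows. It is the identity on the coordinates $Z_j$ with $j\ne k,k+1$. On $W\oplus Z_k\oplus Z_{k+1}$ it acts by
$$(f_k^{-1}\oplus f_{k+1}^{-1})\circ U_{\pi(s-k)/2}\circ(\mathrm{Id}\oplus f_k\oplus f_{k+1}).$$
The two definitions at an integer $k\ge2$ agree, since both replace $z_k$ by $f_k^{-1}J(w,f_kz_k)$ and leave the other coordinates unchanged. Each $G_s$ is a positively homogeneous bijection, and there is $M$ independent of $s$ with
$$M^{-1}\|x\|\le\|G_sx\|\le M\|x\|.$$

For every $\gamma>0$ there is $K$, independent of $k$, such that
$$\|f_k^{\pm1}x-f_k^{\pm1}y\|\le K\|x-y\|+\gamma2^{-k}(\|x\|+\|y\|).$$
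Indeed, use (E1) when $2^{-k}\le\gamma$, and (E2) for the finitely many other $k$. Estimates of this form survive composition: choose the error parameter of the outer map first, and then that of the inner map. Thus for every $\gamma>0$ there is $K$ such that
$$\|G_sx-G_{s'}y\|\le K\big(\|x-y\|+r|s-s'|\big)+\gamma2^{-s}r\tag{4}$$
whenever $\|x\|,\|y\|\le r$ and $|s-s'|\le1$. If $s,s'$ lie in adjacent intervals, pass through the integer between them. The same estimate holds for the inverses.

Put $s(r)=\max\{1,\log_2r\}$, $G(0)=0$, and
$$Gx=\|x\|\,\frac{G_{s(\|x\|)}x}{\|G_{s(\|x\|)}x\|}\qquad(x\neq0).$$
This is a norm-preserving bijection. Its inverse is given by the same formula with $G_s^{-1}$ in place of $G_s$.

Let $\|y\|\le\|x\|=r$. If $\|y\|\le r/2$, then $\|Gx-Gy\|\le3\|x-y\|$. Otherwise $s=s(r)$ and $s'=s(\|y\|)$ satisfy
$$|s-s'|\le1,\qquad r|s-s'|\le3\|x-y\|,\qquad 2^{-s}r\le1.$$
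Using (4) and the inequality $\big\|a/\|a\|-b/\|b\|\big\|\le2\|a-b\|/\|a\|$, we obtain
$$\|Gx-Gy\|\le(1+8MK)\|x-y\|+2M\gamma .$$
Since $\gamma$ is arbitrary, $G$ is uniformly continuous. The same argument applies to $G^{-1}$. ∎

### Two norms on a tree

Fix $T=T_\alpha$. Since $T$ is countable, we can choose exponents $p_t\in(1,p]$ so close to $1$ that the numbers $\eta_t=1-2^{1/p_t-1}$ satisfy $\sum_t(|t|+1)\eta_t<\infty$. Put $\kappa_t=\sum_{s\succeq t}\eta_s$. Then
$$\sum_{t\in T}\kappa_t<\infty .$$

**The lattice $L$.** For $u\in c_{00}(T)$, define
$$N_t(u)=|u(t)|+\big\|(N_{tj}(u))_j\big\|_{p_t},\qquad N=N_\emptyset .$$
These are lattice seminorms, with $N_t\le N$ and $N(e_t)=1$. The completion $L$ under $N$ is reflexive, by induction. For $1\le r\le p$, the space $\ell_r$ is $p$-concave with constant $1$. Another induction therefore gives
$$N(u+v)^p\ge N(u)^p+N(v)^p\quad\text{for disjointly supported }u,v.\tag{5}$$

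**The space $E$.** For $x\in c_{00}(T)$, define
$$A_t(x)=\big\|(P_{tj}(x))_j\big\|_{p_t},\qquad
P_t(x)=\max\{A_t(x),\,x(t)+A_t(-x)\}.$$
By induction these functions are nonnegative and sublinear. They satisfy $A_t\le P_t\le P_\emptyset$ and $P_t(x)-P_t(-x)=x(t)$. Hence
$$\|x\|=P_\emptyset(x)+P_\emptyset(-x)$$
is a norm dominating $\|x\|_\infty$. Let $E$ be the completion.

Write $x_j$ for the restriction of $x$ to the $j$-th subtree of the root, equipped with the analogous norm, and put $a=\|(\|x_j\|)_j\|_{p_\emptyset}$. The definition gives
$$\max\{|x(\emptyset)|,a\}\le\|x\|\le2|x(\emptyset)|+2a.$$
So $E$ is reflexive, by induction.

**The change of variables.** For $u\in c_{00}(T)$, let
$$\psi_t(u)=N_t(u^+)-N_t(u^-),\qquad\Psi u=(\psi_t(u))_{t\in T}\in c_{00}(T).$$

**Lemma 4.2.** *For all $u,v\in c_{00}(T)$ and $t\in T$,*
$$P_t(\Psi u)=N_t(u^+),\qquad P_t(-\Psi u)=N_t(u^-),\tag{6}$$
$$|\psi_t(u)-\psi_t(v)-\psi_t(u-v)|\le\min\big\{3N(u-v),\ 4\kappa_t(N(u)+N(v))\big\}.\tag{7}$$

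*Proof.* Put $a_\pm=\|(N_{tj}(u^\pm))_j\|_{p_t}$, so that
$$\psi_t(u)=u(t)+a_+-a_-.\tag{8}$$
If (6) holds at the children of $t$, then
$$P_t(\Psi u)=\max\{a_+,\,u(t)+a_+\}=N_t(u^+).$$
The other identity follows because $\Psi$ is odd. This proves (6).

For nonnegative sequences $a,b$ and $r\ge1$,
$$\|a+b\|_r\ge(\|a\|_r^r+\|b\|_r^r)^{1/r}\ge2^{1/r-1}(\|a\|_r+\|b\|_r).$$
Since $\kappa_{tj}+\eta_t\le\kappa_t$, induction gives
$$N_t(f+g)\ge(1-\kappa_t)(N_t(f)+N_t(g))\qquad(f,g\ge0).$$
For three nonnegative vectors it follows that
$$0\le\sum_{i=1}^3N_t(f_i)-N_t\Big(\sum_{i=1}^3f_i\Big)\le2\kappa_t\sum_{i=1}^3N_t(f_i).$$
Put $w=u-v$ and apply this to both sides of the identity
$$u^++v^-+w^-=u^-+v^++w^+.$$
The left side of (7) is then at most $2\kappa_t(N(u)+N(v)+N(w))$, which gives the second bound. The first bound follows from $|\psi_t(u)-\psi_t(v)|\le2N(w)$ and $|\psi_t(w)|\le N(w)$. ∎

The vector $y_t=\Psi e_t=\sum_{s\preceq t}e_s$ has norm $1$ in $E$, by (6). Consequently $1\le\|e_t\|\le2$ and
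$$\|x\|\le2\|x\|_1.\tag{9}$$

Call $H\subset T$ a *head* if it is finite and closed under initial segments. Let $\pi_H$ be restriction to $H$. By induction, $P_t(\pi_Hx)\le P_t(x)$ for all $t$ and $x$: the left side vanishes for $t\notin H$, and for $t\in H$ the recursion is monotone in the values at the children. Thus $\|\pi_H\|\le1$, and $(e_t)$ is a basis of $E$ in any enumeration that lists parents before children.

By reflexivity, $y_{tj}-y_t=e_{tj}\to0$ weakly as $j\to\infty$. Lemma 2.1 now gives
$$\operatorname{Sz}(X^*)>\alpha\quad\text{for every separable reflexive }X\text{ containing }E.\tag{10}$$

### Straightening $E$ outside a head

For a head $H$, let $E_H=\pi_HE$. Let $L^H\subset L$ be the subspace of vectors that vanish on $H$. Put
$$\varepsilon_H=8\sum_{t\notin H}\kappa_t .$$
This tends to $0$ as $H$ exhausts $T$.

**Lemma 4.3.** *There is a $(5,2\varepsilon_H)$-equivalence from $E_H\oplus_pL^H$ onto $E$.*

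*Proof.* On $c_{00}(T\setminus H)$, define $\Psi_H=(\mathrm{Id}-\pi_H)\Psi$. This is a positively homogeneous bijection of $c_{00}(T\setminus H)$. Indeed, given $x$, equation (8) determines $u=\Psi_H^{-1}x$ from children to parents. The solution is supported on initial segments of nodes in the support of $x$, so it is finitely supported. By (6) it satisfies
$$u(t)=x(t)-A_t(x)+A_t(-x)\qquad(t\notin H).\tag{11}$$

We claim that
$$N(u)\le\|\Psi_Hu\|\le4N(u).\tag{12}$$
The upper bound follows from (6) and $\|\mathrm{Id}-\pi_H\|\le2$. For the lower bound, $P_t(\pm\Psi_Hu)=N_t(u^\pm)$ for $t\notin H$. For $t\in H$ we have $u(t)=0$ and $P_t\ge A_t$, so induction gives $P_t(\pm\Psi_Hu)\ge N_t(u^\pm)$. At the root this yields $\|\Psi_Hu\|\ge N(u^+)+N(u^-)\ge N(u)$.

Let $x=\Psi_Hu$ and $y=\Psi_Hv$. By (7) and (9),
$$\|x-y-\Psi_H(u-v)\|\le\varepsilon_H(N(u)+N(v)).$$
Combining this with (12), we get
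$$\|x-y\|\le4N(u-v)+\varepsilon_H(N(u)+N(v)),\tag{13}$$
$$N(u-v)\le\|x-y\|+\varepsilon_H(\|x\|+\|y\|).\tag{14}$$

To verify (E2), take a larger head $H'$. Using the first bound of (7) on $H'\setminus H$ and the second bound elsewhere gives
$$\|x-y\|\le(4+6|H'|)N(u-v)+\varepsilon_{H'}(N(u)+N(v)).$$
For the inverse, each coordinate (11) is a $3$-Lipschitz function of $x$. The restriction of $u$ to $T\setminus H'$ equals $\Psi_{H'}^{-1}(\mathrm{Id}-\pi_{H'})x$. Applying (14) for $H'$ gives
$$N(u-v)\le(2+3|H'|)\|x-y\|+2\varepsilon_{H'}(\|x\|+\|y\|).$$

Thus $\Psi_H$ and its inverse satisfy (E2). In particular they are uniformly continuous on bounded sets. They extend to mutually inverse maps between $L^H$ and $\ker\pi_H$, with the same estimates. By (13) and (14), the map $(h,u)\mapsto h+\Psi_Hu$ is the required equivalence. ∎

*Proof of Theorem B.* Choose heads $H_k$ with $2\varepsilon_{H_k}\le4^{-k}$, and set
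$$W=\ell_p(E),\qquad Z_k=\ell_p\big(E_{H_k}\oplus_pL^{H_k}\big),\qquad
Y=\Big(\sum_kZ_k\Big)_{\ell_p},\qquad X=W\oplus_pY .$$
These spaces are separable and reflexive. By Lemmas 4.3 and 4.1, $X$ and $Y$ are uniformly homeomorphic.

The space $Y$ is an $\ell_p$-sum of finite-dimensional spaces and coordinate subspaces of $L$. By (5), it has a $1$-unconditional finite-dimensional decomposition satisfying the lower $p$-estimate with constant $1$. So $Y$ is $p$-AUC. By (10), $\operatorname{Sz}(X^*)>\alpha\ge\omega$, and $X$ is not AUC-able. ∎

## 5. A metric characterization: proofs of Theorems C and D

### Brooms

A *broom* is a weighted graph constructed as follows.

1. Take a tree $T\ne\{\emptyset\}$. At each non-leaf $t$, give all edges from $t$ to its children the same length $\lambda_t>0$. Require every root-to-leaf path to have length $1/2$.
2. Add a vertex called the top. Join each leaf to the top by its own finite path, called a *handle*, of total length $1/2$.

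Edges are oriented from the root to the top.

Let $\Gamma_m$ be the broom on $T_m$ in which all edges, including handle edges, have length $1/(2m)$. Up to scaling, this is the countably branching bundle graph with code $(0,1,\dots,m,m,\dots,m,0)$ in the notation of [S]. In particular, $\Gamma_1$ is the countably branching diamond.

An *iterated broom of depth $n$* is a sequence of graphs $G_0,\dots,G_n$. Here $G_0$ is one oriented edge of length $1$, and $G_{k+1}$ is obtained by replacing each edge of $G_k$ with a broom scaled to the length of that edge. Different edges may receive different brooms. If all of them are $\Gamma_m$, we obtain $\Gamma_m^{\oslash n}$.

A map $f$ from the vertices of $G_n$ into a metric space $M$ is *$\delta$-separating* if:

* $d(f(a),f(b))\le\ell$ for every edge $(a,b)$ of $G_n$ of length $\ell$;
* $d(f(v),f(v'))\ge\delta\lambda$ whenever $v,v'$ are distinct children of one tree node in one of the inserted brooms, where $\lambda$ is the scaled length of the edges from that node to its children.

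Let $\beta_n(M)$ be the supremum of the $\delta\ge0$ for which some iterated broom of depth $n$ has a $\delta$-separating map into $M$. Let $b_n(M)$ be the same supremum for the single graph $\Gamma_{2^n}^{\oslash n}$.

### The obstruction

**Proposition 5.1.** *If an iterated broom of depth $n$ has a $\delta$-separating map into a reflexive space $Y$, with $\delta>0$, then $\bar\delta_Y(\delta/2)\le2/n$.*

*Proof.* Let $f$ be the map and put $\gamma=\bar\delta_Y(\delta/2)$. Let $L_k$ be the supremum of $\|f(b)-f(a)\|/\ell$ over the edges $(a,b)$ of $G_k$, where $\ell$ is the length of the edge. The triangle inequality gives $L_0\le\dots\le L_n\le1$. It suffices to prove
$$L_k\le L_{k+1}-\gamma/2.$$

Fix an edge $(a,b)$ of $G_k$ of length $\ell$, and a norm-one functional $y^*$ with $y^*(f(b)-f(a))=\|f(b)-f(a)\|$. Let $t$ be a non-leaf of the broom replacing this edge. The vectors
$$v_j=\frac{f(tj)-f(t)}{\ell\lambda_t}$$
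are $\delta$-separated and have norm at most $L_{k+1}$. After passing to a subsequence, they converge weakly to some $w$, and $\|v_j-w\|\ge\delta/2$ for all $j$.

Write $w=\|w\|e$ with $\|e\|=1$. Since $\|w\|\le1$, inequality (2) gives
$$1+\gamma\le\liminf_j\|e+v_j-w\|\le L_{k+1}+1-\|w\|.$$
So $\|w\|\le L_{k+1}-\gamma$. Given $\eta>0$, some child therefore satisfies $y^*(v_j)\le L_{k+1}-\gamma+\eta$.

Start at the root, choose such children until a leaf is reached, and then follow its handle. Summing the increments of $y^*\circ f$ gives
$$\|f(b)-f(a)\|\le\frac\ell2(L_{k+1}-\gamma+\eta)+\frac\ell2L_{k+1}.$$
Let $\eta\to0$ and take the supremum over edges. ∎

### Constructing separating maps

**Lemma 5.2.** *Let $X$ be separable and reflexive. Let $(u_i)$ be weakly null, with $\inf_i\|u_i\|>0$ and $\|u_i\|\le2$, and let $\eta>0$. There are a broom and indices $i(t)$, for $t\ne\emptyset$, that are distinct on siblings and have the following property. If*
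$$z_\emptyset=0,\qquad z_{tj}=z_t+\lambda_tu_{i(tj)},$$
*then $\|z_t\|\le\eta$ at every leaf $t$.*

*If $X$ has type $r>1$, there is a constant $C_X$ such that the broom can be taken to be $\Gamma_m$ whenever $C_Xm^{1/r-1}\le\eta$.*

*Proof.* Since $X^*$ is separable, $X$ has an equivalent Fréchet differentiable norm $|\cdot|\ge\|\cdot\|$ [DGZ, Chapter II]. The function $g=|\cdot|^2$ is of class $C^1$. For $z\in X$, let $\lambda(z)$ be the largest $\lambda\in\{2^{-k}:k\ge1\}$ such that
$$\|z'-z\|\le2\lambda\quad\Longrightarrow\quad\|g'(z')-g'(z)\|\le\eta^2/2 .$$
By continuity of $g'$, this number exists and is locally bounded away from zero.

We construct the tree from the root. Let $h_t$ be the length of the path from the root to $t$. If $h_t=1/2$, make $t$ a leaf. Otherwise put
$$\lambda_t=\min\{\lambda(z_t),\,1/2-h_t\},$$
and assign to the children of $t$ distinct indices $i$ with $g'(z_t)(u_i)\le\eta^2$. There are infinitely many such indices, because $(u_i)$ is weakly null. The mean value theorem gives
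$$g(z_{tj})\le g(z_t)+2\eta^2\lambda_t .$$
Hence $g(z_t)\le\eta^2$ at every leaf.

Along an infinite branch we would have $\lambda_t=\lambda(z_t)$ at every node and $\sum\lambda_t\le1/2$. The points $z_t$ would then converge while $\lambda(z_t)\to0$. This contradicts the local lower bound, so there is no infinite branch.

Now suppose that $X$ has type $r>1$. By the Brunel–Sucheston theorem, a subsequence of $(u_i)$ generates a suppression $1$-unconditional spreading model $(\tilde u_i)$; see [BeL]. Therefore
$$\Big\|\sum_{i\le m}\tilde u_i\Big\|\le2\,\mathbb E\Big\|\sum_{i\le m}\pm\tilde u_i\Big\|\le4\tau_rm^{1/r},$$
where $\tau_r$ is the type $r$ constant of $X$. For fixed $m$, we can thus pass to a subsequence in which every sum of $m$ distinct terms has norm at most $5\tau_rm^{1/r}$. On $T_m$, take $i(j_1,\dots,j_k)=j_1+\dots+j_k$ in this subsequence. Then $\|z_t\|\le\frac52\tau_rm^{1/r-1}$ at every leaf. ∎

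**Proposition 5.3.** *Let $X$ be separable and reflexive, and suppose $s_\varepsilon^n(B_X)\ne\emptyset$. Then some iterated broom of depth $n$ has an $\varepsilon/4$-separating map into $X$. If $X$ has nontrivial type and $n\ge n_0(X)$, the iterated broom can be taken to be $\Gamma_{2^n}^{\oslash n}$.*

*Proof.* Put $K_i=s_\varepsilon^i(B_X)$. We construct $G_k$ and $f$ so that every edge $(a,b)$ of $G_k$, of length $\ell$, satisfies
$$\frac{f(b)-f(a)}\ell=y+e\quad\text{for some }y\in K_{n-k}\text{ and }\|e\|\le k/n.\tag{15}$$
For $k=0$, send the endpoints to $0$ and to a point of $K_n$.

Let $k<n$ and consider an edge as in (15). The weak topology on $B_X$ is metrizable, so there are $y_i\in K_{n-k-1}$ converging weakly to $y$ with $\|y_i-y\|>\varepsilon/2$. By weak lower semicontinuity of the norm, we may pass to a subsequence with $\|y_i-y_j\|\ge\varepsilon/2$ for $i\ne j$.

Apply Lemma 5.2 to $u_i=y_i-y$ and $\eta=1/(2n)$, and replace the edge with the resulting broom. With $h_t$ the unscaled distance from the root to $t$, define
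$$f(t)=f(a)+\ell\big(h_t(y+e)+z_t\big)$$
on its tree. Interpolate linearly along each handle.

The difference quotient on the tree edge $(t,tj)$ is $y_{i(tj)}+e$. On the handle from a leaf $t$, it is $y+e-2z_t$. Since $K_{n-k}\subset K_{n-k-1}$ and $\|2z_t\|\le1/n$, both satisfy (15) at stage $k+1$. The images of distinct children of $t$ are at distance at least $\ell\lambda_t\varepsilon/2$.

At stage $n$, all difference quotients have norm at most $2$. So $f/2$ is $\varepsilon/4$-separating.

If $X$ has type $r>1$, then $C_X2^{n(1/r-1)}\le1/(2n)$ for all large $n$. In that case every broom in the construction can be $\Gamma_{2^n}$. ∎

*Proof of Theorem C.* An equivalent renorming changes $\beta_n(X)$ by at most a factor independent of $n$. If $X$ is AUC-able, Proposition 5.1 and the monotonicity of $\bar\delta$ give $b_n(X)\le\beta_n(X)\to0$.

If $X$ is not AUC-able, the renorming theorem gives $\varepsilon>0$ with $s_\varepsilon^n(B_X)\ne\emptyset$ for every $n$. By Proposition 5.3, $\beta_n(X)\ge\varepsilon/4$ for all $n$. If $X$ has nontrivial type, then also $b_n(X)\ge\varepsilon/4$ for all large $n$. ∎

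*Proof of Theorem D.* Kalton [K1, §4] proved that a Banach space with nontrivial type that coarsely embeds into a reflexive space is reflexive. So $X$ is reflexive.

Let $F:X\to Y$ satisfy (1). Suppose that $n\ge n_0(X)$ and $s_\varepsilon^n(B_X)\ne\emptyset$. Proposition 5.3 gives an $\varepsilon/4$-separating map $f:\Gamma_{2^n}^{\oslash n}\to X$.

All edge lengths occurring in this iterated broom are at least $2^{-n(n+1)}$. Hence, for sufficiently large $R$, the map
$$v\longmapsto\frac{F(Rf(v))}{2AR}$$
is $\varepsilon/(16A^2)$-separating into $Y$. By Proposition 5.1, $n\le2/\bar\delta_Y(\varepsilon/(32A^2))$. Therefore
$$\operatorname{Sz}(X^*,\varepsilon)\le n_0(X)+1+\frac{2}{\bar\delta_Y\big(\varepsilon/(32A^2)\big)} .$$
Both remaining assertions follow from the renorming theorem. ∎

The targets in Theorem A contain the spaces $\ell_\infty^n$ uniformly. I do not know whether the first question of the introduction has a positive answer when the target has finite cotype.
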